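# The independence number of a sparse random graph is asymptotically normal at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $c>0$, the independence number of $G(n,c/n)$ has variance asymptotic to $\sigma(c)^2n$ and satisfies a central and a local limit theorem. Previous methods stop at the threshold $c=e$. We also prove that the limiting independence ratio is continuously differentiable in $c$ and is not analytic at $c=e$.

## 1. Introduction

Kolesnik [12] determined the large deviations of the greedy independent set in $G(n,c/n)$. His motivation was the threshold $c=e$, beyond which the true optimum $\alpha(G(n,c/n))$ is poorly understood. We determine the limit law of the optimum for all $c$.

**Previous results.** Bayati, Gamarnik and Tetali [2] proved that $\alpha(G(n,c/n))/n$ converges to a constant $f(c)$. For $c\le e$, leaf removal [11, 1] gives
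$$f(c)=f_{\rm KS}(c):=\omega+c\omega^2/2,\qquad\text{where }\omega=e^{-c\omega}.$$
Weigt and Hartmann [20] predicted that replica symmetry breaks at $c=e$.

A central limit theorem for $c<1$ follows from Pittel [17]. For $c<e$ it follows from the theorem of Glasgow, Kwan, Sah and Sawhney [7] on the matching number, because the matching and independence numbers then sum to $n+O_P(1)$. Their leaf-removal analysis also treats $c=e$. For $c>e$, leaf removal leaves a core of linear size and no longer determines $\alpha$.

Other central limit theorems for optimization on sparse graphs [3, 10] use correlation decay. The recent proofs of the Mézard–Parisi formula [13, 15] concern the leading order only. Gaussian fluctuations at all temperatures are known for fully connected Gaussian spin glasses with a field [4]. To my knowledge, neither a limit law for $\alpha$ nor the convergence of $\operatorname{Var}\alpha/n$ was known for any $c>e$.

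**Theorem 1.** For every $c>0$ there is $\sigma=\sigma(c)\in(0,\infty)$ with the following properties. Let $np_n\to c$ and $\alpha_n=\alpha(G(n,p_n))$.

1. $\operatorname{Var}\alpha_n/n\to\sigma^2$ and $(\alpha_n-E\alpha_n)/\sqrt n\Rightarrow N(0,\sigma^2)$.
2. Uniformly in $k\in\mathbb Z$,
$$P(\alpha_n=k)=(2\pi\sigma^2n)^{-1/2}e^{-(k-E\alpha_n)^2/(2\sigma^2n)}+o(n^{-1/2}).$$
3. If $2m_n/n\to c$, then part 1 holds for $G(n,m_n)$ with $\sigma^2$ replaced by $\sigma^2-2cf'(c)^2$, which is positive.

**Theorem 2.** The function $f$ is continuously differentiable on $(0,\infty)$. Moreover $f(c)<f_{\rm KS}(c)$ for every $c>e$, so $f$ is not analytic at $e$.

The variance is given by the series (11), whose coefficients we do not compute in closed form. The strict inequality in Theorem 2 is a short consequence of a known interpolation bound. The rest needs a new argument.

**Outline.** An orthogonal expansion reduces Theorem 1 to one statement: the mean gain from attaching a fixed tree at random places is asymptotically the same for all typical graphs. Section 2 shows that, under an independence property, these gains are determined by the probabilities that roots of attached trees lie in every optimum. Section 3 obtains that property by a perturbation of size $o(\sqrt n)$. Sections 4 and 5 show that those probabilities are unique, by splitting vertices in one sample and merging vertices in another.

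**Conventions.** Fix $c>0$. A sequence $G=G(N_n,p_n)$, indexed by an infinite set of integers $n$, is *admissible* if $N_n/n\to1$ and $np_n\to c$. We write whp for "with probability tending to 1". We use three standard facts about admissible sequences:

- The maximum degree is at most $\log n$ whp.
- The graph converges locally, in probability, to the Poisson($c$) Galton–Watson tree.
- The number of embeddings of a fixed tree, possibly with some degrees prescribed, divided by $n$, converges to a constant in probability and in mean.

## 2. Gadgets and a uniqueness principle

A *gadget* is a finite rooted tree whose vertices may carry finitely many *stubs* (half-edges). Its root has a rational weight in $(0,2]$, and all other vertices have weight 1. It is a *unit* gadget if the root also has weight 1. We use the following notation.

- $a[w]$ is $a$ with its root weight changed to $w$.
- $a\oplus b$, for a unit gadget $b$, is obtained by making the root of $b$ a new child of the root of $a$.
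- $\bullet$ is the unit gadget with one vertex and no stubs.
- $s_k(a)$ is $\bullet$ with $k$ copies of $a$ added as children.

A *cost function* is an increasing function $Y$ on finite subsets of $\mathbb N$ with $0\le Y(S)\le|S|$. Cost functions form a compact space in the product topology. We consider random cost functions whose law is invariant under permutations of $\mathbb N$.

Let $A$ be a weighted forest with stubs labelled by distinct integers. For $I\subset V(A)$, let $w(I)$ be its weight and $\partial I$ the set of labels of its stubs. Define
$$\Delta(A)=\max\{w(I)-Y(\partial I):I\text{ independent in }A\}.$$
For a vertex $o$, let $X_o$ be the maximum over $I\ni o$ minus the maximum over $I\not\ni o$. Put
$$h_o=\Delta(A)-\Delta(A-o)=(X_o)_+\in[0,w(o)].$$
These quantities are continuous in $Y$. In a disjoint union of gadgets, $X_a$ and $h_a$ denote the values at the root of $a$.

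Joining two roots forces one of them to be omitted, so it lowers $\Delta$ by $\min(h_a,h_b)$. Hence
$$h_{a\oplus b}=h_a-\min(h_a,h_b),\tag{1}$$
where the right side is computed in $a\sqcup b$.

Call the law of $Y$ *regular* if the following hold for all gadgets $a_0,\dots,a_k$.

- **(S)** The law of $(h_{a_1},\dots,h_{a_k})$ is the same in $a_1\sqcup\dots\sqcup a_k$ as in $a_0\sqcup\dots\sqcup a_k$.
- **(I)** In $a_0\sqcup\dots\sqcup a_k$, the event $\{h_{a_0}>0\}$ is independent of $(h_{a_1},\dots,h_{a_k})$.

For the rest of this section all laws are regular, and gadgets may be random with finite support. Each occurrence of a random gadget is an independent sample, independent of $Y$. Properties (S) and (I) extend to this setting by averaging. Write $\mathbf 1_a=\mathbf 1\{h_a>0\}$ and
$$x(a)=Eh_a,\qquad \rho(a)=P(h_a>0),\qquad r(b,a)=E[(h_b-h_a)_+\mathbf 1_a].$$
By (S), (I) and (1),
$$E\min(h_a,h_b)=\rho(a)x(b)-r(b,a),\qquad x(b\oplus a)=(1-\rho(a))x(b)+r(b,a).\tag{2}$$

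**Lemma 3.** Let $a$ be a unit gadget and $w\in(0,2]$ be rational. Then $x(s_k(a)[w])^{1/k}$ and $\rho(s_k(a)[w])^{1/k}$ both tend to $1-\rho(a)$.

*Proof.* Write $b_k=s_k(a)[w]$. By (2), $w\rho(b_k)\ge x(b_k)\ge w(1-\rho(a))^k$.

For the upper bound, let $A$ consist of $k$ copies of $a$, with set of roots $O$. Then $h_{b_k}>0$ exactly when $\Delta(A)-\Delta(A-O)<w$. Obtain $A'$ from $A$ by lowering every root weight by a small rational $\varepsilon$. Let $N$ count the roots with $h>0$ in $A'$. These roots lie in every optimum of $A'$, so
$$\Delta(A)\ge\Delta(A')+\varepsilon N\ge\Delta(A-O)+\varepsilon N.$$
By (S) and (I), $N$ is binomial with parameters $k$ and $\rho(a[1-\varepsilon])=P(h_a>\varepsilon)$. Therefore
$$\limsup_k\rho(b_k)^{1/k}\le\lim_k P(N<w/\varepsilon)^{1/k}=1-P(h_a>\varepsilon).$$
Let $\varepsilon\downarrow0$. ∎

**Lemma 4.** Fix two regular laws, unit gadgets $a_1,\dots,a_m$, finitely many rational weights $w\in(0,2]$, and $\varepsilon>0$. There is a unit gadget $b$ such that, under both laws and for all these $i$ and $w$,
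$$x(b[w])>0,\qquad r(b[w],a_i)\le\varepsilon x(b[w]).$$

*Proof.* Let $a$ be uniform among $a_1,\dots,a_m$ and $\bullet\oplus\bullet$. The last gadget has $h=0$, so $\rho(a)<1$. Put $b_k=s_k(a)[w]$. Then $x(b_k)>0$, and by (2) and Lemma 3,
$$\frac1K\sum_{k<K}\log\Big(1+\frac{r(b_k,a)}{(1-\rho(a))x(b_k)}\Big)\longrightarrow0.$$
The summands are nonnegative. So $r(b_k,a)\le\varepsilon x(b_k)/(m+1)$ for a set of $k$ of density one. Choose $k$ in all the finitely many such sets, and take $b=s_k(a)$. Since $r(b_k,a_i)\le(m+1)r(b_k,a)$, this $b$ works. ∎

**Proposition 5.** If two regular laws give the same value of $\rho(a)$ for every unit gadget $a$, then they give the same value of $x(a)$ for every unit gadget $a$.

*Proof.* For each law let $\kappa=\inf x(a)/\rho(a)$, over unit gadgets with $\rho(a)>0$.

*Step 1.* We show that all unit gadgets $a,b$ satisfy
$$E\min(h_a,h_b)\ge\kappa\rho(a)\rho(b).\tag{3}$$
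By Lemma 4, choose $d$ with $x(d)>0$ and $r(d,a),r(d,b)\le\varepsilon x(d)$. In $a\sqcup b\sqcup d$ we have, pointwise,
$$\mathbf 1_d\min(h_a,h_b)\ge \mathbf 1_a\mathbf 1_bh_d-\mathbf 1_a(h_d-h_a)_+-\mathbf 1_b(h_d-h_b)_+.$$
Taking expectations gives $\rho(d)E\min(h_a,h_b)\ge(\rho(a)\rho(b)-2\varepsilon)x(d)$. Since $x(d)\ge\kappa\rho(d)$ and $\rho(d)>0$, letting $\varepsilon\downarrow0$ proves (3).

*Step 2.* Fix a rational $\eta\in(0,1/2)$. For each law choose a unit gadget $a_*$ with $\rho(a_*)>0$ and
$$\frac{x(a_*)}{\rho(a_*)}\le\begin{cases}(1+\eta)\kappa,&\kappa>0,\\ \eta^2/2,&\kappa=0.\end{cases}$$
Lemma 4 gives one gadget $b$, common to both laws, with $x(b[w])>0$ and $r(b[w],a_*)\le\eta\rho(a_*)x(b[w])$ for $w\in\{1,1-\eta\}$. Applying the first identity of (2) in both orders,
$$(1-\eta)\rho(a_*)x(b[w])\le E\min(h_{a_*},h_{b[w]})\le\rho(b[w])x(a_*).\tag{4}$$

*Step 3.* For a unit gadget $a$, set $a_0=a$, $a_{k+1}=a_k\oplus b$, and $T(a)=\sum_{k\ge0}\rho(a_k)$. We claim that, under each law,
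$$x(a)\le x(b)T(a)\le\frac{x(a)+\eta}{1-\eta}.\tag{5}$$
We use $x(a_k)-x(a_{k+1})=E\min(h_{a_k},h_b)$, and prove the upper bound first.

If $\kappa>0$, then summing (3) gives $\kappa\rho(b)T(a)\le x(a)$. By (4), $x(b)\le\frac{1+\eta}{1-\eta}\kappa\rho(b)$. As $x(a)\le1$, the upper bound follows.

If $\kappa=0$, then (4) with $w=1-\eta$, followed by Markov's inequality, gives
$$E(h_b-\eta)_+\le\eta^2P(h_b>\eta)\le\eta x(b).$$
Pointwise,
$$h_b\mathbf 1_{a_k}\le\min(h_{a_k},h_b)+(h_b-\eta)_+\mathbf 1_{a_k}+\eta\mathbf 1\{0<h_{a_k}\le h_b\}.$$
By (1), the last event has probability $\rho(a_k)-\rho(a_{k+1})$. Using (I),
$$(1-\eta)x(b)\rho(a_k)\le x(a_k)-x(a_{k+1})+\eta\big(\rho(a_k)-\rho(a_{k+1})\big).$$
Summing gives the upper bound in this case too.

In particular $T(a)<\infty$, so $x(a_k)\le\rho(a_k)\to0$. Summing $x(a_k)-x(a_{k+1})\le x(b)\rho(a_k)$ gives the lower bound in (5).

Since $x(\bullet)=1$, (5) yields $T(a)/T(\bullet)=x(a)+O(\eta)$. The left side is the same under both laws. Let $\eta\downarrow0$. ∎

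## 3. A perturbation that produces regular laws

From now on gadgets are deterministic. For a vertex-weighted graph, $\alpha$ denotes the maximum weight of an independent set. Vertices of $G$ have weight 1. To *attach* a forest, we add it on new vertices and join each stub to an independent uniform vertex of $G$.

Enumerate all gadgets as $g_1,g_2,\dots$. Let $J$ be maximal such that $g_1,\dots,g_J$ have at most $\log n$ vertices and stubs in total. Let $M=n^{1/4}$, and let $u$ be uniform on $[0,1/\log n]^J$.

For each $j\le J$, attach to $G$ an independent Poisson($M$) number of copies of $g_j$, each with its root weight raised by $u_j$. Call the result $B$. The added weight has mean at most $3M\log n$. Whp both the added weight and the number of added stubs are at most $\sqrt n$. This construction adapts the perturbation methods of Ghirlanda–Guerra [6] and Panchenko [14].

Write $P_*$ and $E_*$ for probability and expectation given $(G,u)$. With $v_1,v_2,\dots$ independent and uniform in $V(G)$, define
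$$Y_n(S)=\alpha(B)-\alpha(B-\{v_i:i\in S\}).$$
For this cost function, $\Delta(A)$ is the increase in $\alpha(B)$ when $A$ is also attached. A vertex $o$ of $A$ lies in every optimum if and only if $X_o>0$, and in some optimum if and only if $X_o\ge0$.

**Lemma 6.** There are sets $\Omega_n$ with $P((G,u)\in\Omega_n)\to1$ such that every subsequential limit of the $P_*$-laws of $Y_n$, along points of $\Omega_n$, is regular.

*Proof.* Attaching one more copy of $g_j$, with its root weight raised by $u_j$, changes the $P_*$-law of $B$ by $O(M^{-1/2})$ in total variation. The raise itself changes every $X_o$ by at most $1/\log n$. Hence:

(∗) Adding a fixed gadget to a fixed forest changes the joint $P_*$-law of the variables $X_o$ of that forest by $o(1)$ in Lévy–Prokhorov distance, uniformly in $(G,u)$.

This gives (S).

For (I), let $\pi_o$ be the fraction of optimal sets of $B$ that contain $o$. Let $Q_j$ be the sum of $\pi_o$ over the roots of the attached copies of $g_j$.

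Fix $G$ and all coordinates of $u$ except $t=u_j$. Write $H(t)=\alpha(B)$ and $\Phi(t)=E_*H(t)$. The function $H$ is convex with subgradient $Q_j$, and $\Phi$ is increasing and $M$-Lipschitz. For $s=M^{-1/4}$, convexity gives
$$s|Q_j-E_*Q_j|\le\Phi(t+s)+\Phi(t-s)-2\Phi(t)+\sum_{z\in\{-s,0,s\}}|H-\Phi|(t+z).$$
The second difference of $\Phi$ has integral at most $s^2M$ over any interval. One added gadget changes $H$ by at most three times its number of vertices. So the Poincaré inequality for Poisson processes bounds the conditional variance of $H$ by $9M\log^2n$. Averaging over $t$,
$$E|Q_j-E_*Q_j|\le sM\log n+9s^{-1}\sqrt M\log n=10M^{3/4}\log n.$$
Let $\Omega_n$ be the set where $\sum_{j\le J}E_*|Q_j-E_*Q_j|\le M^{7/8}$. Its probability tends to 1 by Markov's inequality.

Fix gadgets $a_0=g_j,a_1,\dots,a_k$ and a bounded continuous $\varphi\ge0$. Define
$$\Theta=M^{-k}\sum\varphi\big(\alpha(B)-\alpha(B-o_1),\dots,\alpha(B)-\alpha(B-o_k)\big).$$
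The sum is over tuples of distinct attached copies of $a_1,\dots,a_k$, with roots $o_1,\dots,o_k$. Both $\Theta$ and $Q_j/M$ have bounded moments of every order. Thus their conditional covariance tends to 0 on $\Omega_n$.

Apply the Mecke formula for Poisson processes to $\Theta Q_j/M$, $\Theta$ and $Q_j/M$. In the product, terms that use one copy twice contribute $O(1/M)$. Now use $\mathbf 1\{X_o>0\}\le\pi_o\le\mathbf 1\{X_o\ge0\}$ and the portmanteau theorem. The raises $u_i$ tend to 0, so every limit law satisfies
$$E[\varphi\,\mathbf 1\{X_{a_0}>0\}]\le E\varphi\cdot P(X_{a_0}\ge0),\qquad E[\varphi\,\mathbf 1\{X_{a_0}\ge0\}]\ge E\varphi\cdot P(X_{a_0}>0).$$
Here $\varphi=\varphi(h_{a_1},\dots,h_{a_k})$. The left sides are computed in the full forest. The factors on the right are computed in $a_1\sqcup\dots\sqcup a_k$ and in $a_0$, respectively.

Apply these inequalities with the root weight of $a_0$ lowered by a small rational $\varepsilon$. This lowers $X_{a_0}$ by exactly $\varepsilon$ and changes each $h_{a_i}$ by at most $\varepsilon$. Letting $\varepsilon\downarrow0$ gives $E[\varphi\mathbf 1_{a_0}]=E\varphi\cdot\rho(a_0)$. Together with (S), this is (I). ∎

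## 4. Splitting and merging vertices

For a unit gadget $a$, let $\hat a$ be the tree obtained by giving each stub a new endpoint, called a *port*. A *copy of $a$ in $G$* is an injection $V(\hat a)\to V(G)$ such that the edges of $G$ meeting the image of $V(a)$ are exactly the images of the edges of $\hat a$. The number of copies, divided by $n$, converges to a positive constant.

Call an independent set $I$ *near-maximum* if $|I|\ge\alpha(G)-\sqrt n$. Let $\operatorname{occ}_I(a)$ be the fraction of copies of $a$ whose root lies in $I$.

Let $m^+(a)$ be the infimum of the numbers $m$ such that, for every admissible sequence, whp all near-maximum $I$ satisfy $\operatorname{occ}_I(a)\le m$. Define $m^-(a)$ as the corresponding supremum for the inequality $\operatorname{occ}_I(a)\ge m$.

**Proposition 7.** For every unit gadget $a$ and all large $k$,
$$m^+(s_{2k}(a))\le2m^-(s_k(a)).$$

We need a concavity lemma, proved by the interpolation method of [2]; compare Salez [18].

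Consider graphs whose vertices are coloured *open* or *closed*. A sequence $\Gamma_n$ has *profile* $\nu$ if:

- for each finite connected coloured graph $C$, it has $(\nu_C+o(1))n$ components isomorphic to $C$;
- $|V(\Gamma_n)|/n\to\sum_C|V(C)|\nu_C<\infty$.

The number of open vertices is then $(\theta+o(1))n$, where $\theta$ is determined by $\nu$. Let $\Gamma_n^*$ be obtained by joining each pair of open vertices independently with probability $p_n$.

**Lemma 8.** Fix $\theta>0$. On profiles with open density $\theta$ there is a midpoint concave function $\Lambda$ such that $\alpha(\Gamma_n^*)/n\to\Lambda(\nu)$ in probability whenever $\Gamma_n$ has profile $\nu$ and $np_n\to c$.

*Proof.* If $\Gamma$ has $N$ open vertices, add Poisson($c\theta N/2$) edges with independent uniform open endpoints. A loop forbids its vertex. Let $\Psi(\Gamma)$ be the expected independence number of the result.

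By coupling the edge sets, deleting a vertex changes $\Psi$ by $O(1)$, and $E\alpha(\Gamma_n^*)=\Psi(\Gamma_n)+o(n)$. The Efron–Stein inequality gives $\operatorname{Var}\alpha(\Gamma_n^*)=O(n)$.

We claim that
$$\Psi\Big(\bigsqcup_i\Gamma^i\Big)\ge\sum_i\Psi(\Gamma^i).\tag{6}$$
Let $V_i$ be the open set of $\Gamma^i$ and $V=\bigcup V_i$. Interpolate linearly from the edge intensity on the right of (6) to that on the left. A new edge lowers $\alpha$ by 1 exactly when both endpoints lie in the intersection $K$ of all maximum independent sets. So the derivative of $E\alpha$ along the interpolation is
$$\frac{c\theta}2E\Big[\sum_{i:V_i\neq\emptyset}\frac{|K\cap V_i|^2}{|V_i|}-\frac{|K\cap V|^2}{|V|}\Big].$$
This is nonnegative by Cauchy–Schwarz, proving (6).

Let $\Gamma_n$ and $\Gamma'_n$ have the same profile. For $n$ large and $n'$ much larger, $\Gamma'_{n'}$ and $\lfloor n'/n\rfloor$ copies of $\Gamma_n$ become isomorphic after deleting an arbitrarily small fraction of their vertices. Thus (6) gives
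$$\liminf\Psi(\Gamma'_{n'})/n'\ge\limsup\Psi(\Gamma_n)/n.$$
So the limit $\Lambda(\nu)$ exists and depends only on $\nu$. Finally, the union of graphs with profiles $\nu$ and $\nu'$ has profile $(\nu+\nu')/2$ at scale $2n$. Hence (6) gives midpoint concavity. ∎

By passing to almost surely convergent subsequences, the lemma also applies to random $\Gamma_n$ that have profile $\nu$ in probability.

*Proof of Proposition 7.* Put $b=s_k(a)$ and $b'=s_{2k}(a)$. Take $k$ so large that the root is the unique vertex of maximum degree in both $\hat b$ and $\hat b'$.

*Revealing a subcritical part.* Fix a small $\delta>0$. Close each vertex of $G$ independently with probability $\delta$. Let $\Gamma$ be the spanning subgraph formed by the edges with a closed endpoint. Given $\Gamma$, the graph $G$ has the law of $\Gamma^*$.

A path of length $\ell$ in $G$ lies in $\Gamma$ with probability at most $(2\delta)^{\ell/2}$. For $2\delta c^2<1$, the local limit of $\Gamma$ is therefore almost surely finite. So $\Gamma$ has, in probability, a profile $\nu$ that depends only on $c$ and $\delta$.

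Let $C$ and $C'$ be the trees $\hat b$ and $\hat b'$, with ports open and all other vertices closed. Then $\nu_C,\nu_{C'}>0$.

*The components are a nearly fair sample of the copies.* Let $I$ be an independent set determined by $G$. We claim that whp the fraction of $C$-components with root in $I$ is $\operatorname{occ}_I(b)+O(\delta)$, and likewise for $C'$ and $b'$. Implied constants depend only on $a,k,c$.

Given $G$, a copy of $b$ becomes such a component with probability $\delta^{|V(b)|}(1-\delta)^D$. Here $D$ counts the vertices outside the image of $V(b)$ that are ports or neighbours of ports. Whp the average of $D$ over copies is $O(1)$, and $1-\delta D\le(1-\delta)^D\le1$. This proves the claim for the conditional expectations of the counts. When the maximum degree is at most $\log n$, the conditional variances are at most $n(\log n)^{O(1)}$. Each component comes from the same number of copies, all with the same root. The claim follows.

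*Two opposite operations.* Fix $0<\varepsilon<\min(\nu_{C'},\nu_C/2)$.

- Form $\Gamma^+$ by choosing $\lfloor\varepsilon n\rfloor$ uniformly random $C'$-components and splitting each root into two vertices with $k$ children each. Each chosen component becomes two $C$-components.
- Form $\Gamma^-$ by choosing $\lfloor\varepsilon n\rfloor$ uniformly random disjoint pairs of $C$-components and identifying the two roots in each pair. Each pair becomes one $C'$-component.

The resulting profiles satisfy $\nu^++\nu^-=2\nu$ and have open density $1-\delta$. The choices are independent of the edges between open vertices. Keeping those edges therefore realizes $(\Gamma^\pm)^*$.

Let $m<m^+(b')$. Along some admissible sequence, with probability bounded below, there is a near-maximum $I$ with $\operatorname{occ}_I(b')>m$. Every split root that lies in $I$ can be replaced by both of its halves. Hence
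$$\Lambda(\nu^+)\ge\Lambda(\nu)+\varepsilon(m-O(\delta)).$$

Let $m'>m^-(b)$. Along a possibly different admissible sequence, with probability bounded below, there is a near-maximum $I$ with $\operatorname{occ}_I(b)<m'$. Removing all merged roots from $I$ leaves an independent set. Hence
$$\Lambda(\nu^-)\ge\Lambda(\nu)-2\varepsilon(m'+O(\delta)).$$

Concavity gives $m\le2m'+O(\delta)$. Let $\delta\downarrow0$, $m\uparrow m^+(b')$ and $m'\downarrow m^-(b)$. ∎

## 5. Convergence of the gains

**Lemma 9.** Let $G$ be admissible, $a$ a unit gadget, and $\varepsilon>0$. Whp over $(G,u)$,
$$P_*(X_a>\varepsilon)\le m^+(a)+\varepsilon,\qquad P_*(X_a\ge-\varepsilon)\ge m^-(a)-\varepsilon.$$

*Proof.* Fix $K$. Attach $K$ further, marked copies of $a$. This turns $G$ into $G'$ and $B$ into $B'$. Let $I$ be a uniformly random optimal set of $B'$, and let $U$ be the fraction of marked roots in $I$. By (∗),
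$$P_*(X_a>\varepsilon)-o(1)\le E_*U\le P_*(X_a\ge-\varepsilon)+o(1).\tag{7}$$

Relabel the vertices of $G'$ at random. We claim that the marked graph $G'$ is within $o(1)$ in total variation of the following model: sample $G(N_n+K|V(a)|,p_n)$ and mark $K$ independent uniform copies of $a$ in it.

Indeed, whp the ports of the attached copies are distinct. Given this, the first model has density
$$Z^K\,\mathbf 1\{\text{the marked copies are disjoint}\}/EZ_K$$
with respect to the second. Here $Z$ counts copies of $a$ and $Z_K$ counts $K$-tuples of disjoint copies. This density tends to 1 in probability, because $Z/EZ\to1$, $EZ_K\sim(EZ)^K$, and the marked copies are disjoint whp. The claim follows.

At a further cost of $o(1)$ in total variation, let the stubs of the perturbation choose their endpoints in all of $V(G')$. In the resulting model the marks are independent uniform copies in $G'$, even given $B'$ and $I$. Also $I\cap V(G')$ is near-maximum in $G'$ whp, because the perturbation has weight at most $\sqrt n$. The binomial variance bound gives
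$$E(U-m^+(a))_++E(m^-(a)-U)_+\le K^{-1/2}+o(1).$$
Combine this with (7) and Jensen's inequality. Let $n\to\infty$ and then $K\to\infty$. ∎

**Proposition 10.** Let $A$ be a finite forest with stubs and with all weights 1. Along every admissible sequence, $E_*\Delta(A)$ converges in probability to a constant depending only on $A$ and $c$.

*Proof.* By a diagonal argument, shrink $\Omega_n$, keeping its probability $1-o(1)$, so that each inequality of Lemma 9 with rational $\varepsilon$ holds on $\Omega_n$ for large $n$. Every limit law along points of $\Omega_n$ is then regular. Since $X_{a[2]}=X_a+1$, the portmanteau theorem shows that it satisfies
$$\rho(a)\le m^+(a),\qquad m^-(a)\le\rho(a[2])$$
for all unit gadgets $a$.

Take two such limits, possibly from different admissible sequences, with associated functions $\rho$ and $\rho'$. By Proposition 7, for large $k$,
$$\rho(s_{2k}(a))\le2\rho'(s_k(a)[2]).$$
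Take $k$-th roots. Lemma 3 gives $(1-\rho(a))^2\le1-\rho'(a)$, and therefore
$$\rho'(a)\le2\rho(a)\quad\text{for every unit gadget }a.$$
Apply this to $s_k(a)$ and take $k$-th roots again. We get $1-\rho'(a)\le1-\rho(a)$. By symmetry, $\rho=\rho'$ on unit gadgets, and hence on their mixtures.

By Proposition 5, all limit laws have the same values $x(a)$ for unit $a$. Deleting the vertices of $A$ one at a time and using (S) writes $E\Delta(A)$ as a sum of such values. By compactness, $E_*\Delta(A)$ converges to this common value uniformly on $\Omega_n$. ∎

## 6. Proof of Theorem 1

Let $G=G(n,p)$ with $p=p_n$, and put $F(G)=E[\alpha(B)\mid G]$. This function is invariant under isomorphisms, and
$$0\le F-\alpha\le3M\log n=o(\sqrt n).$$
Adding any number of edges at one vertex changes $F$ by an amount in $[-1,0]$. It suffices to prove part 1 for $F$.

We use the orthogonal expansion of graph statistics, as in Janson [9]. Let $\xi_e$ be the edge indicators and $D_eF=F|_{\xi_e=1}-F|_{\xi_e=0}$. For an edge set $H$, put $D_H=\prod_{e\in H}D_e$ and $\chi_H=\prod_{e\in H}(\xi_e-p)$. Then
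$$F=\sum_HE[D_HF]\chi_H.\tag{8}$$
The terms are orthogonal, with squared norms $W(H)=(p(1-p))^{|H|}(ED_HF)^2$, and
$$\sum_H|H|W(H)=\sum_ep(1-p)E(D_eF)^2\le n^2p/2.\tag{9}$$

Let $\tau$ be a fixed nonempty connected edge set with vertex set $R$, and put $Z_\tau=E[D_\tau F\mid G-R]$. Then $|Z_\tau|\le2^{|\tau|}$. Parseval's identity for $Z_\tau$ gives
$$\sum_{H'\ne\emptyset,\ V(H')\cap R=\emptyset}W(\tau\cup H')=(p(1-p))^{|\tau|}\operatorname{Var}Z_\tau.\tag{10}$$

**Tree coefficients converge.** Suppose $\tau$ is a tree. Give each vertex of $R$ an independent Poisson($c$) number of stubs. For $S\subset\tau$, let $A_S$ be the forest $(R,S)$ with these stubs.

Outside an event of probability $o(1)$, uniformly in $G-R$, we can couple so that:

- there are no edges inside $R$ other than those in $\tau$;
- the edges leaving $R$ are these stubs, attached to $G-R$;
- the perturbation is attached to $G-R$.

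Since the alternating differences are bounded,
$$Z_\tau=\sum_{S\subset\tau}(-1)^{|\tau|-|S|}E[\Delta(A_S)\mid G-R]+o(1).$$
Here $\Delta$ refers to the admissible sequence $G-R$, and $0\le\Delta(A_S)\le|R|$. By Proposition 10 and dominated convergence, $Z_\tau\to z_\tau$ in $L^2$, for a constant $z_\tau=z_\tau(c)$.

For a single edge write $z=z_\tau$. Adding the edge never increases $\Delta$, and it lowers $\Delta$ by 1 when neither endpoint has a stub. Hence $z\le-e^{-2c}$.

**The other terms are negligible.** Fix $K$ and consider edge sets with $|H|\le K$. If a connected $\tau$ contains a cycle, then $|R|\le|\tau|$. By (10) and the bound on $Z_\tau$, all $H$ with a component isomorphic to $\tau$ have total weight $O(n^{|R|}p^{|\tau|})=O(1)$.

If $\tau$ is a tree, (10) shows that the disconnected $H$ with a component isomorphic to $\tau$ have total weight $O(n)\operatorname{Var}Z_\tau=o(n)$.

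Let $L_K=\sum z_H\chi_H$, summed over all trees $H$ in the complete graph with $1\le|H|\le K$. Using (9) for $|H|>K$,
$$\limsup_n\frac1nE(F-EF-L_K)^2\le\frac c{2K}.$$
Also $\operatorname{Var}L_K/n$ converges to the part with $|\tau|\le K$ of the series
$$\sigma^2=\sum_\tau\frac{c^{|\tau|}z_\tau^2}{|\operatorname{Aut}\tau|},\tag{11}$$
taken over isomorphism classes of trees with at least one edge. By (9) and the bound on $z$, we have $ce^{-4c}/2\le\sigma^2\le c/2$.

**Normality.** The joint cumulant of $\chi_{H_1},\dots,\chi_{H_j}$ vanishes unless the union of these trees is connected. If the union has $\ell$ edges, the cumulant is $O(p^\ell)$. A connected union has at most $\ell+1$ vertices, so there are $O(n^{\ell+1})$ such tuples.

Thus every fixed cumulant of $L_K$ is $O(n)$, and $L_K/\sqrt n$ is asymptotically normal. Letting $K\to\infty$ proves part 1.

**Part 2.** Let $V_0$ be the set of vertices in components of order at most 2, and let $N=|V_0|$. Chebyshev's inequality for the number of isolated vertices gives $N\ge e^{-c}n/2$ with probability $1-O(1/n)$. Assume this, and condition on $V_0$ and $G-V_0$.

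Then $G[V_0]$ is a random matching with, say, $T$ edges, and $\alpha(G)=\alpha(G-V_0)+N-T$. The generating polynomial of the matchings of any graph has only real roots [8]. So $T$ is distributed as a sum of independent Bernoulli variables. Moreover,
$$\frac{P(T=j+1)}{P(T=j)}=\frac p{1-p}\cdot\frac{(N-2j)(N-2j-1)}{2(j+1)}.$$
At the mode $j_0$, both $j_0$ and $N-2j_0$ are therefore of order $n$. The ratio is $1+O(n^{-1/2})$ for $|j-j_0|\le\sqrt n$. Hence $\max_jP(T=j)=O(n^{-1/2})$, which forces $\operatorname{Var}T=\Omega(n)$.

For sums of independent Bernoulli variables, $|Ee^{itT}|\le e^{-(1-\cos t)\operatorname{Var}T}$. So for some $\gamma>0$,
$$|Ee^{it\alpha_n}|\le e^{-\gamma nt^2}+O(1/n)\qquad(|t|\le\pi).$$
Part 2 follows from part 1 by Fourier inversion and dominated convergence.

**Part 3.** Take $p=m_n/\binom n2$. The centred edge count is $\sum_e\chi_e$. The cumulant argument therefore gives joint asymptotic normality of $\alpha_n$ and the edge count. In the limit, the conditional variance of the first given the second is $\tilde\sigma^2=\sigma^2-cz^2/2$.

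Conditioned on having $m_n\pm\varepsilon\sqrt n$ edges, $G(n,p)$ can be coupled with $G(n,m_n)$ so that their independence numbers differ by at most $\varepsilon\sqrt n$. Letting $\varepsilon\downarrow0$,
$$\big(\alpha(G(n,m_n))-E\alpha_n\big)/\sqrt n\Rightarrow N(0,\tilde\sigma^2).$$
Azuma's inequality gives sub-Gaussian tails at scale $\sqrt n$, so the first two moments converge as well. We show below that $z=2f'(c)$.

It remains to see that $\tilde\sigma^2>0$. Otherwise $z_\tau=0$ for all trees with at least two edges. By (8), forcing $k$ given edges at one vertex to be present would then change $EF$ by $kz+o(1)$. This change is at least $-1$, which contradicts $z<0$ for large $k$. ∎

## 7. Proof of Theorem 2

**Differentiability.** The definition of $F$ does not involve $c$. Put $\psi_n(c)=EF(G(n,c/n))/n$. Then $\psi_n\to f$ and
$$\psi_n'(c)=\frac{n-1}{2n}ED_eF.$$
Section 6 shows that $\psi_n'(c_n)\to z(c)/2$ whenever $c_n\to c>0$. This implies that $z$ is continuous and that $\psi_n'\to z/2$ locally uniformly. Thus $f$ is $C^1$, with $f'=z/2$.

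**An upper bound.** We use the one-step interpolation bound of Franz–Leone [5] and Panchenko–Talagrand [16], and include its short proof in our setting. Let $y>0$, let $\pi_1,\pi_2,\dots$ be i.i.d. in $[0,1]$, and let $D$ be an independent Poisson($c$) variable. Then
$$f(c)\le\frac1yE\log\Big(1+(e^y-1)\prod_{j\le D}(1-\pi_j)\Big)-\frac c{2y}E\log\big(1-(1-e^{-y})\pi_1\pi_2\big).\tag{12}$$

Let $(\gamma_i)$ be a Poisson process on $\mathbb R$ with intensity $e^{-ys}ds$. For bounded i.i.d. $V_i$ independent of it, the mapping theorem gives
$$E\max_i(\gamma_i+V_i)=E\max_i\gamma_i+y^{-1}\log Ee^{yV_1}.\tag{13}$$
A *signal* $\zeta$ is generated by sampling a fresh $\pi$ and then independent Bernoulli($\pi$) bits $\zeta_i$. At time $t\in[0,1]$, take independently:

- Poisson($ctn/2$) edges with independent uniform endpoints in $[n]$;
- Poisson($c(1-t)$) signals at each vertex;
- Poisson($ctn/2$) pairs $(\zeta,\zeta')$ of independent signals.

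Let $H_t$ be the maximum of $\gamma_i+|I|-\sum_{\rm pairs}\zeta_i\zeta_i'$. It is taken over indices $i$ and independent sets $I$ in which no vertex has a signal with $\zeta_i=1$.

Let $h_v\le1$ be the loss from forbidding $v$. For a fresh signal, let $h_\zeta$ be the loss from requiring $\zeta_i=0$, capped at 1. A new edge $uv$, a new signal at $v$, and a new pair cost $\min(h_u,h_v)$, $\min(h_v,h_\zeta)$ and $\min(h_\zeta,h_{\zeta'})$, respectively. Hence
$$\frac d{dt}EH_t=-\frac{cn}2E\int_0^1\big(P_v(h_v>s)-P_\zeta(h_\zeta>s)\big)^2ds\le0,$$
where $P_v$ averages over a uniform vertex and $P_\zeta$ over a fresh signal. Evaluating $EH_1\le EH_0$ by (13), conditionally on the counts and the variables $\pi$, gives (12).

**Strict inequality.** We perturb around the replica symmetric choice, in the spirit of Toninelli [19]. Take $E\pi_1=\omega$ and $E\pi_1^2=q$; any $q\in[\omega^2,\omega]$ is possible. As $y\downarrow0$, the right side of (12) equals
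$$f_{\rm KS}(c)+\tfrac y2\,g(q)+O(y^2),\qquad g(q)=\omega-\omega^2e^{cq}-\tfrac c2(\omega^2-q^2).$$
We have $g(\omega)=g'(\omega)=0$ and $g''(\omega)=c(1-c\omega)$. For $c>e$ we have $c\omega>1$, so $g(q)<0$ for $q$ slightly below $\omega$. A small $y$ then gives $f(c)<f_{\rm KS}(c)$.

Since $f_{\rm KS}$ is analytic on $(0,\infty)$ and equals $f$ on $(0,e]$, the function $f$ is not analytic at $e$. ∎
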